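\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\Q{{\mathbb Q}}
\newcommand\PP{{\mathbb P}^1}
\newcommand\MM{{\mathcal M}}
\newcommand\KK{{\mathcal K}}
\newcommand\dee{\partial}
\newcommand\Rat{\operatorname{Rat}}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}
\newcommand\no{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Local rigidity of bifurcation currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bifurcation currents of two marked holomorphic families of rational maps are mutually singular, unless the marked orbits are algebraically related or both families consist of power, Chebyshev or Latt\`es maps. This answers, in a stronger form, a question of Favre and Gauthier. As a consequence, generalized Mandelbrot sets are rigid near each of their boundary points. The main step adapts Merenkov's rescaling argument for Schottky maps.
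\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

\no
Let $\Lambda$ be a connected complex manifold. A \emph{family} of degree $d$ over $\Lambda$ is a holomorphic map $f\colon t\mapsto f_t$ from $\Lambda$ to the space $\Rat_d$ of rational maps of degree $d$. A \emph{dynamical pair} $(f,a)$ consists of a family of degree $d\ge2$ and a \emph{marked point}, i.e., a holomorphic map $a\colon\Lambda\to\PP$. We write $a_n(t)=f_t^n(a(t))$. The \emph{bifurcation current} of the pair is
$$
T_{f,a}=\lim_{n\to\infty}d^{-n}a_n^*\omega,
$$
where $\omega$ is the spherical area form of mass one. It is supported exactly where the sequence $(a_n)$ fails to be normal, and it is a measure when $\dim\Lambda=1$; see~\cite{DeM03,DF08}. The pair is \emph{active} if $T_{f,a}\ne0$. Two such currents are called \emph{mutually singular} if their trace measures are.

If $f_t=p$ does not depend on $t$, then $T_{f,a}=a^*\mu_p$, where $\mu_p$ is the measure of maximal entropy of $p$. If all $f_t$ are polynomials and $a$ takes values in $\C$, we speak of a \emph{polynomial pair}. The support of $T_{f,a}$ is then the boundary of the \emph{generalized Mandelbrot set}
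$$
M(f,a)=\{t\in\Lambda\colon\ (a_n(t))\ \text{is bounded}\}.
$$

A rational map is \emph{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt\`es map; see~\cite{Mi06}. These maps form a Zariski closed subset of $\Rat_d$. A family is \emph{exceptional} if all its members are. In any other family, the exceptional members are confined to a proper analytic subset of $\Lambda$.

Two pairs $(f,a)$ and $(g,b)$ over $\Lambda$ can be viewed as maps and points defined over the field $\MM$ of meromorphic functions on $\Lambda$. We say that two active pairs are \emph{related} if, for some $k,l\ge1$, the orbit of $(a,b)$ under $(f^k,g^l)$ lies on an algebraic curve in $\PP\times\PP$ defined over $\MM$. The simplest example is $g=f$ and $a_r=b_s$. Lemma~\ref{L:Struct} below describes the general form of a relation.

To what extent does the bifurcation current determine the pair? Baker and DeMarco~\cite{BD11,BD13} recovered a relation from the equality of two generalized Mandelbrot sets in a polynomial family over the affine line. Favre and Gauthier~\cite{FG22} treated polynomial pairs over algebraic curves, using all places of a number field. Among the open questions in their introduction they ask for a purely Archimedean statement: are two complex analytic pairs with the same bifurcation measure necessarily related (in their terminology, entangled)? Results of this type are known in two further settings. Critical points in algebraic families were treated by Ji and Xie~\cite{JX2}, with arithmetic input. For constant families there is the work of Levin and Przytycki~\cite{LP97}, Dujardin, Favre and Gauthier~\cite{DFG23}, and Ji and Xie~\cite{JX1}. See~\cite{BH26,DM26} for recent progress on relations between the maps themselves. As for the shape of parameter sets, the Mandelbrot set is not a filled Julia set~\cite{GKN16}, and Luo~\cite{Lu21} showed that it has no non-trivial local conformal symmetries.

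We answer the question of Favre and Gauthier for rational maps, over any $\Lambda$, and under a much weaker hypothesis. Theorem~\ref{T:Main} states that \emph{if $f$ is not exceptional, then either $T_{f,a}$ and $T_{g,b}$ are mutually singular, or the pairs are related and the currents are proportional}. The assumption on $f$ is needed: for $f_t=g_t=z^2$ the measures are pull-backs of arc length on the unit circle. In Section~\ref{S:Appl} we deduce that two non-exceptional polynomial pairs are related as soon as their Mandelbrot sets agree near one boundary point. We also show that local isomorphisms between Mandelbrot sets of algebraic families are algebraic, and that the bifurcation current of the moduli space of rational maps has no non-trivial local symmetries.

The central idea comes from Merenkov's work on Schottky maps~\cite[Theorems~4.1 and~5.2]{Me14}. He magnifies a map that is close to the identity at the scale of its own displacement. In the limit one sees a translation of a weak tangent, which is impossible, and so convergent sequences of maps must stabilize. A similar magnification, at a repelling fixed point of a single map, was used earlier by Levin~\cite{Le90}. We apply the idea to two nearby marked points in Theorem~\ref{T:Stab}. Since the displacement dictates the scale, we need to understand weak tangents at prescribed scales, and this is what Lemma~\ref{L:WT} provides. The strategy of transferring information from a typical parameter to its dynamical plane is that of~\cite{JX2}. We use two rigidity theorems for individual maps, from~\cite{Le90} and~\cite{JX1}; they are stated in Section~\ref{S:Uniq}.

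\section{Dynamical pairs and weak tangents}\label{S:Pairs}

\no
Discs in $\C$ are written $B(z,r)$, and $\D=B(0,1)$. Distances in $\PP$ refer to the metric $|dz|/(1+|z|^2)$. The spherical derivative of a map $\alpha$ of one variable is $\alpha^\#=|\alpha'|/(1+|\alpha|^2)$. Thus $\alpha^*\omega=\pi^{-1}(\alpha^\#)^2\,dx\,dy$, and we normalize $dd^c=(2\pi)^{-1}\Delta$.

Locally on $\Lambda$, a family $f$ lifts to a holomorphic family $F_t$ of homogeneous polynomial maps of $\C^2$. The function
$$
G_F(t,v)=\lim_{n\to\infty}d^{-n}\log\|F_t^n(v)\|,\qquad v\ne0,
$$
is continuous and plurisubharmonic, and $T_{f,a}=dd^cG_F(t,\hat a(t))$ for any local lift $\hat a$ of $a$; see~\cite{DeM03,DF08}. In particular, $T_{f,a}$ has continuous potentials and gives no mass to proper analytic subsets. In terms of the continuous function $u(t,[v])=G_F(t,v)-\log\|v\|$ we have
\begin{equation}\label{E:Pot}
d^nT_{f,a}=T_{f,a_n}=a_n^*\omega+dd^cu(t,a_n(t)).
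\end{equation}

\begin{lemma}\label{L:Semi}
Let $(h,c)$ be a pair, and let $f$ and $X$ be families with $\deg X\ge1$ and $X_t\circ h_t=f_t^k\circ X_t$ for all $t$. Then
$$
T_{f,X(c)}=\deg X\cdot T_{h,c}.
$$
\end{lemma}
\no
\emph{Proof.}
Choose local lifts $\hat X$, $H$, $F$. After multiplying $H$ by a non-vanishing holomorphic function of $t$, we have $\hat X_t\circ H_t=F_t^k\circ\hat X_t$. Since $\log\|\hat X_t(v)\|=\deg X\cdot\log\|v\|+O(1)$, it follows that $G_F(t,\hat X_t(v))=\deg X\cdot G_H(t,v)$.
\qed

\medskip

Given two pairs $(f,a)$ and $(g,b)$, let $A_{k,l,N}$ be the set of $t\in\Lambda$ such that the orbit of $(a(t),b(t))$ under $(f_t^k,g_t^l)$ lies in the zero set of a non-zero form of bidegree $(N,N)$. Let $A$ be the union of these sets over all $k,l,N\ge1$.

\begin{lemma}\label{L:Crit}
If two active pairs are related, then $A_{k,l,N}=\Lambda$ for some $k,l,N$. If they are not related, then $A$ has Lebesgue measure zero.
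\end{lemma}
\no
\emph{Proof.}
Consider the infinite matrix whose $n$-th row lists the monomials of bidegree $(N,N)$ in homogeneous coordinates of $(a_{kn},b_{ln})$. The set $A_{k,l,N}$ is the common zero set of its minors of order $(N+1)^2$, and so it is analytic. These minors vanish identically if and only if the columns are linearly dependent over $\MM$. Both statements follow.
\qed

\medskip

\begin{lemma}\label{L:Struct}
Let $(f,a)$ and $(g,b)$ be related pairs of degrees $d$ and $e$, where $f$ is not exceptional. Then there are $k,l\ge1$, $r,s\ge0$, non-constant $X,Y,h\in\MM(z)$, and $c\in\PP(\MM)$ such that
\begin{equation}\label{E:Semi}
X\circ h=f^k\circ X,\qquad Y\circ h=g^l\circ Y,
\end{equation}
and $a_r=X(c)$, $b_s=Y(c)$. Moreover, $d^k=e^l$, and the currents $T_{f,a}$ and $T_{g,b}$ are proportional.
\end{lemma}
\no
\emph{Proof.}
By~\eqref{E:Pot} the points $a_n$ are pairwise distinct, and so are the points $b_n$. The Zariski closure of the orbit of $(a,b)$, taken over an algebraic closure of $\MM$, therefore has dimension one. Each of its one-dimensional components contains infinitely many points of the orbit. Hence it is defined over $\MM$ and is neither horizontal nor vertical. The map $(f^k,g^l)$ sends such components to such components. After replacing it by an iterate, we find an invariant component $Z$.

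The induced self-map $h$ of the normalization of $Z$ and the two projections $X,Y$ satisfy~\eqref{E:Semi}. So $\deg h=d^k=e^l\ge2$, and the genus is at most one. If it were one, then $f_t^k$, and hence $f_t$, would be a Latt\`es map for all $t$ outside a proper analytic subset. Thus the genus is zero. Some point $(a_r,b_s)$ of the orbit is a smooth point of $Z$. It lifts to an $\MM$-point $c$ of the normalization, which is therefore $\PP$ over $\MM$.

Outside a proper analytic subset of $\Lambda$, the maps $X,Y,h$ are families and $c$ is a marked point. There Lemma~\ref{L:Semi} gives
$$
d^r\deg Y\cdot T_{f,a}=e^s\deg X\cdot T_{g,b},
$$
and neither side charges the subset that was removed.
\qed

\medskip

We now fix a local setting, which remains in force through Theorem~\ref{T:Stab}. The family $f$ and its lift are defined over a neighborhood of $\overline\D$. On $\overline\D\times\PP$ the function $u$ is bounded, and for some $L\ge1$,
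\begin{equation}\label{E:Lip}
\dist(f_t(x),f_s(y))\le L\big(|t-s|+\dist(x,y)\big).
\end{equation}
For a plane domain $\Omega$ and holomorphic maps $\tau\colon\Omega\to\D$ and $\alpha\colon\Omega\to\PP$, we write $T_f[\tau,\alpha]$ for the bifurcation measure of the pair $(f_{\tau(\cdot)},\alpha)$, and we put $\alpha_n(z)=f^n_{\tau(z)}(\alpha(z))$. For a sequence $(\tau_j,\alpha_j)$ these iterates are denoted by $\alpha_{j,n}$. Convergence of maps is locally uniform.

Formula~\eqref{E:Pot} has two immediate consequences. First, for every test function $\psi$ on $\Omega$,
\begin{equation}\label{E:Area}
\Big|\int\psi\,\alpha_n^*\omega-d^n\int\psi\,dT_f[\tau,\alpha]\Big|\le\sup|u|\cdot\|\Delta\psi\|_{L^1}.
\end{equation}
Second, if $\tau_j\to0$ and $\alpha_{j,n_j}\to\gamma$, then
\begin{equation}\label{E:Conv}
d^{n_j}T_f[\tau_j,\alpha_j]\to\gamma^*\mu_{f_0}\quad\text{weakly}.
\end{equation}
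The limit has no atoms. It is zero if $\gamma$ is constant, and otherwise its support is the preimage of the Julia set $J$ of $f_0$.

The next lemma shows that all weak tangents of a bifurcation measure have this form, up to a constant factor. Zalcman's lemma is used for a related purpose in~\cite[Lemma~2.3]{DFG23}, and the fact that rescaling limits factor through all iterates is familiar from~\cite{LM97}.

\begin{lemma}\label{L:WT}
Suppose that $\tau_j\to0$, that $(\alpha_j)$ is a normal sequence on $\Omega$, and that $n_j\ge0$. If the measures $d^{n_j}T_f[\tau_j,\alpha_j]$ are uniformly bounded on each compact subset of $\Omega$, then the sequence $(\alpha_{j,n_j})$ is normal.
\end{lemma}
\no
\emph{Proof.}
Suppose it is not. By Zalcman's lemma~\cite{Za75}, along a subsequence there are $z_j\to z_*\in\Omega$ and $r_j\to0$ such that the maps
$$
R_j(\zeta)=\alpha_{j,n_j}(z_j+r_j\zeta)
$$
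converge on $\C$ to a non-constant meromorphic function $R$. By~\eqref{E:Area} we have $\int_\C R^*\omega<\infty$, so $R$ is rational by Picard's theorem. Also $n_j\to\infty$, because a subsequence of $(\alpha_{j,n_j})$ with bounded $n_j$ is normal.

Fix $k$ and let $S_j(\zeta)=\alpha_{j,n_j-k}(z_j+r_j\zeta)$. Since $\tau_j\to0$, we have $f_0^k\circ S_j\to R$. Near any point of $\C$, the maps $f_0^k\circ S_j$ with large $j$ omit a fixed open set, and so the same is true of the maps $S_j$. By Montel's theorem a subsequence of $(S_j)$ converges to some $S$, and $R=f_0^k\circ S$. The function $S$ has finite valence, so it is rational. Hence $\deg R\ge d^k$. This cannot hold for all $k$.
\qed

\medskip

\begin{corollary}\label{C:Unif}
For every $C>0$ there is $\eta\in(0,1)$ with the following property. Let $\tau$ and $\alpha$ be defined on $B(0,2)$, with $|\tau|<\eta$ and $\diam\alpha(B(0,2))<\eta$. Suppose that the measure $\nu=d^nT_f[\tau,\alpha]$ has mass at most $C$. Then
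$$
\alpha_k^\#\le1/\eta\quad\text{on}\ B(0,3/2)\quad\text{for}\ 0\le k\le n,
$$
and
$$
\nu\{\zeta\in\D\colon\alpha_n^\#(\zeta)<\eta\}\le1/2.
$$
\end{corollary}
\no
\emph{Proof.}
Suppose that $(\tau_j,\alpha_j,n_j)$ is a counterexample for $\eta=1/j$. By Lemma~\ref{L:WT}, the sequence $(\alpha_{j,k_j})$ is normal for every choice of $k_j\le n_j$. So the first inequality holds for large $j$, and the second one must fail. Let $\gamma$ be a limit of $(\alpha_{j,n_j})$. By~\eqref{E:Conv}, the compact set $\{\zeta\in\overline\D\colon\gamma^\#(\zeta)\le s\}$ has $\gamma^*\mu_{f_0}$-measure at least $1/2$ for every $s>0$, and hence for $s=0$. But either $\gamma$ is constant and the measure is zero, or this last set is finite and the measure has no atoms.
\qed

\section{Calculus for marked orbits}\label{S:Calc}

\no
To recognize a translation in a weak tangent, we have to know that the variation of the parameter is negligible along most orbits. Lemma~\ref{L:Exp} gives expansion, and Lemma~\ref{L:Freeze} uses expansion to freeze the parameter.

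Exponential growth of parametric derivatives at typical parameters was established by De Th\'elin, Gauthier and Vigny~\cite{DGV21}. We need a local version with uniform constants.

\begin{lemma}\label{L:Exp}
Let $D_1\Subset D$ be discs in $\C$, and put $\lambda=d^{1/4}$. There are $C>0$ and $\theta\in(0,1)$ such that, for $\alpha(z)=z$, every $\tau\colon D\to\D$ with $|\tau'|\le1$, and every $n\ge0$,
$$
T_f[\tau,\alpha]\{z\in D_1\colon\alpha_n^\#(z)\le\lambda^n\}\le C\theta^n.
$$
\end{lemma}
\no
\emph{Proof.}
Write $\mu=T_f[\tau,\alpha]$. All bounds below hold on compact subsets of $D$, with constants independent of $\tau$, $n$ and $k$. By~\eqref{E:Area}, the mass of $\mu$ is $O(1)$, and the integral of $s=(\alpha_n^\#)^2$ is $O(d^n)$.

Consider the smooth functions
$$
\phi=\log(1+\lambda^{-2n}s),\qquad\chi=e^{-\phi}.
$$
They satisfy $0\le\phi\le s$ and $0<\chi\le1$. Away from the poles of $\alpha_n$,
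$$
\phi=\log\big((1+|\alpha_n|^2)^2+\lambda^{-2n}|\alpha_n'|^2\big)-2\log(1+|\alpha_n|^2).
$$
The first term is subharmonic, being the logarithm of a sum of squared moduli of holomorphic functions. So $\Delta\phi+8s\ge0$ on $D$, and
$$
|\nabla\chi|^2\le\chi|\nabla\phi|^2=\Delta\chi+\chi\Delta\phi\le\Delta\chi+\Delta\phi+8s.
$$
Integration against a cut-off function gives $\int|\nabla\chi|^2=O(d^n)$.

For $k\ge0$ let $v=u(\tau,\alpha_{n+k})$. This function is bounded, and by~\eqref{E:Pot} the signed measure $\Delta v$ has total variation $O(d^{n+k})$. The identity $|\nabla v|^2=\frac12\Delta(v^2)-v\Delta v$, applied to mollifications of $v$, shows that $\int|\nabla v|^2=O(d^{n+k})$. Furthermore, \eqref{E:Lip} gives $\alpha_{n+k}^\#\le(L+1)^k(\alpha_n^\#+1)$, and therefore
$$
\chi\cdot(\alpha_{n+k}^\#)^2\le2(L+1)^{2k}\lambda^{2n}.
$$

Let $\psi\ge0$ be a cut-off function equal to 1 on $D_1$. By~\eqref{E:Pot} and the Cauchy--Schwarz inequality,
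\begin{align*}
\int\psi\chi\,d\mu
&=d^{-n-k}\Big(\int\psi\chi\,\alpha_{n+k}^*\omega-\frac1{2\pi}\int\nabla(\psi\chi)\cdot\nabla v\Big)\\
&=O\big((L+1)^{2k}d^{-n/2}+d^{-k/2}\big).
\end{align*}
We take $k=\lfloor\kappa n\rfloor$, where $\kappa>0$ is defined by $(L+1)^{2\kappa}=d^{1/4}$. The right-hand side is then exponentially small in $n$. It remains to note that $\chi\ge1/2$ wherever $\alpha_n^\#\le\lambda^n$.
\qed

\medskip

\begin{lemma}\label{L:Freeze}
There are $\epsilon_0,C>0$, depending only on $L$ and $\lambda$, with the following property. Let $\tau$ and $\alpha$ be defined on $\D$, and let $0<\epsilon\le\epsilon_0$. Suppose that $\alpha_n$ is injective and that, for $0\le k\le n$,
$$
\diam\alpha_k(\D)\le1/10,\qquad\alpha_k^\#(0)>0,\qquad\diam\tau(\D)\le\epsilon\lambda^{-k}\alpha_k^\#(0).
$$
Then for every $t\in\tau(\D)$ and every $\xi$ with $|\xi|\le1/4$ there is $\xi'\in\D$ such that
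$$
f_t^n(\alpha(\xi))=\alpha_n(\xi')\quad\text{and}\quad|\xi'-\xi|\le C\epsilon.
$$
\end{lemma}
\no
\emph{Proof.}
Let $\Theta_k$ be a rotation of the sphere followed by a linear map, chosen so that $\phi_k=\Theta_k\circ\alpha_k$ satisfies $\phi_k(0)=0$ and $\phi_k'(0)=1$. Put $h_k=\Theta_{k+1}\circ f_t\circ\Theta_k^{-1}$. By~\eqref{E:Lip}, the distance between $f_t\circ\alpha_k$ and $\alpha_{k+1}$ is at most $L\diam\tau(\D)$. This is less than $1/10$ for small $\epsilon_0$, since $\alpha^\#(0)<1$ by the Schwarz lemma. Consequently
\begin{equation}\label{E:Err}
|h_k\circ\phi_k-\phi_{k+1}|\le\epsilon_k:=2L\epsilon\lambda^{-k}\quad\text{on}\ \D,\qquad0\le k<n.
\end{equation}

We first show that all the maps $\phi_k$ are injective on $B(0,3/4)$. Let $\phi$ be univalent on $\D$ with $\phi'(0)=1$, and let $0<s<1$. Koebe's distortion and one-quarter theorems give
$$
|\phi(\zeta')-\phi(\zeta)|\ge s^2/64\quad\text{if}\ |\zeta|<1-s\ \text{and}\ |\zeta'|=1-s/2.
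$$
By Rouch\'e's theorem, a holomorphic function that differs from $\phi$ by at most $s^2/144$ is injective on $B(0,1-s)$. After rescaling, this shows that if $\phi_{k+1}$ is injective on $B(0,r)$, $3/4\le r\le1$, then $h_k\circ\phi_k$ is injective on $B(0,r-12\sqrt{\epsilon_k})$. The same is then true of $\phi_k$. For small $\epsilon_0$ we have $12\sum\sqrt{\epsilon_k}<1/4$, and the claim follows by descending induction from $k=n$.

By Koebe's theorems again, there is an absolute constant $C_1$ such that, for $|\zeta|\le1/2$ and $s\le1/4$, the set $\phi_{k+1}(B(\zeta,s))$ contains the closed disc of radius $s/C_1$ about $\phi_{k+1}(\zeta)$. Starting from $\xi_0=\xi$ and using~\eqref{E:Err}, we can thus choose points $\xi_k$ with
$$
\phi_{k+1}(\xi_{k+1})=h_k(\phi_k(\xi_k)),\qquad|\xi_{k+1}-\xi_k|\le C_1\epsilon_k.
$$
They stay in $B(0,1/2)$ if $\epsilon_0$ is so small that $C_1\sum\epsilon_k<1/4$. Since $\alpha_{k+1}(\xi_{k+1})=f_t(\alpha_k(\xi_k))$, the point $\xi'=\xi_n$ is as required.
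\qed

\section{Local uniqueness of marked points}\label{S:Uniq}

\no
We come to the main results. They rely on the following two theorems, in which $p$ and $q$ are rational maps of degree at least two and $p$ is not exceptional.

\medskip

\no
(L) (Levin~\cite[Theorem~1]{Le90}; see also~\cite[Theorem~2.1]{DFG23}.) \emph{Let $V$ be a disc that meets the Julia set of $p$. If holomorphic maps $\sigma_j\colon V\to\PP$ converge to the identity and satisfy $\sigma_j^*\mu_p=\mu_p$ on $V$, then $\sigma_j$ is the identity for all large $j$.}

\medskip

\no
(JX) (Ji and Xie~\cite[Theorem~1.7]{JX1}.) \emph{Let $V$ be a disc that meets the Julia set of $q$. If $\sigma\colon V\to\PP$ is holomorphic and injective, and $\sigma^*\mu_p$ is a positive multiple of $\mu_q$ on $V$, then the points $(\sigma(y),y)$, $y\in V$, lie on an irreducible algebraic curve that is preperiodic under $(p^k,q^l)$ for some $k,l\ge1$.}

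\medskip

Our first theorem is the counterpart of~\cite[Theorem~5.2]{Me14} for marked points.

\begin{theorem}\label{T:Stab}
Assume that $f_0$ is not exceptional. Suppose that $\tau_j\to0$ on a plane domain $\Omega$, and that $(\alpha_j)$ and $(\tilde\alpha_j)$ converge to the same non-constant map, whose image meets $J$. If the total variation of
$$
T_f[\tau_j,\tilde\alpha_j]-T_f[\tau_j,\alpha_j]
$$
on $\Omega$ tends to 0, then $\tilde\alpha_j=\alpha_j$ for all large $j$.
\end{theorem}
\no
\emph{Proof.}
The common limit sends some non-critical point into $J\setminus\{\infty\}$. Near this point we use $\alpha_j$ as a coordinate. So we may assume that $\Omega$ is a disc $D\subset\C$ centered at a point of $J$, that
$$
\alpha_j(z)=z,\qquad\tilde\alpha_j(z)=z+\delta_j(z),
$$
and that $\tau_j,\delta_j$ and their derivatives tend to 0 uniformly near $\overline D$. Put $\mu_j=T_f[\tau_j,\alpha_j]$ and $\tilde\mu_j=T_f[\tau_j,\tilde\alpha_j]$. Choose positive numbers $\epsilon_j\to0$ with $|\tilde\mu_j-\mu_j|(D)\le\epsilon_j$. By~\eqref{E:Conv} we have $\mu_j\to\mu_{f_0}$, and $\mu_j(D)<2$ for large $j$. If the theorem fails, then after passing to a subsequence no $\delta_j$ vanishes identically.

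Let $D_1\Subset D$ be a concentric disc and $m=\mu_{f_0}(D_1)>0$. For $c\in(0,1)$ define
$$
E_j=\{z\in D_1\colon\alpha_{j,n}^\#(z)\ge c\lambda^n\ \text{for all}\ n\ge0\}.
$$
By Lemma~\ref{L:Exp} there is $N$ such that, for all large $j$, the conditions with $n\ge N$ exclude a set of $\mu_j$-measure less than $m/4$. For $n<N$, the maps $\alpha_{j,n}$ converge to $f_0^n$, whose critical set is $\mu_{f_0}$-null. So if $c$ is small and $j$ is large, these conditions also exclude measure less than $m/4$. We fix such a $c$, and then $\mu_j(E_j)\ge m/4$ for large $j$.

Let $\eta$ be given by Corollary~\ref{C:Unif} for $C=1200\,d/m$. By the Cauchy estimates there is $\rho$ with $0<\rho\le\eta/20$ such that every meromorphic function $\gamma$ on $B(0,1/2)$ with $\gamma^\#\le1/\eta$ and $\gamma^\#(0)\ge\eta$ is injective on $B(0,\rho)$. We now fix an integer $K>10/\rho$ and magnify at $K$ times the scale of the displacement.

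We first select the place at which to magnify. For large $j$, the function $R=K|\delta_j|$ is $1/100$-Lipschitz on $D$ and uniformly small. Its zero set is $\mu_j$-null. Take a maximal disjoint collection of discs $B(z,R(z)/3)$ with $z\in E_j$ and $R(z)>0$, and let $B_i$ be the corresponding discs $B(z,R(z))$. By the Lipschitz bound, the discs $B_i$ cover $E_j\cap\{R>0\}$. The doubled discs $2B_i$ lie in $D$, and a comparison of areas shows that no point belongs to more than 100 of them. Hence
$$
\sum_i\Big(\mu_j(2B_i)+\frac{|\tilde\mu_j-\mu_j|(2B_i)}{\epsilon_j}\Big)\le300,\qquad\sum_i\mu_j(E_j\cap B_i)\ge\frac m4.
$$
So one of these discs, say $B=B(z_j,R_j)$, satisfies $\mu_j(E_j\cap B)>0$ and
\begin{equation}\label{E:Sel}
\mu_j(2B)+\frac{|\tilde\mu_j-\mu_j|(2B)}{\epsilon_j}\le\frac{1200}m\,\mu_j(E_j\cap B).
\end{equation}
Choose $n_j\ge0$ with $1\le d^{n_j}\mu_j(E_j\cap B)<d$. On $B(0,2)$ define
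$$
\iota_j(\zeta)=z_j+K\delta_j(z_j)\zeta,\qquad\beta_j=\alpha_{j,n_j}\circ\iota_j,\qquad\tilde\beta_j=\tilde\alpha_{j,n_j}\circ\iota_j,
$$
and let $\nu_j=d^{n_j}\iota_j^*\mu_j$ and $\tilde\nu_j=d^{n_j}\iota_j^*\tilde\mu_j$. By~\eqref{E:Sel}, the mass of $\nu_j$ is at most $C$, and the total variation of $\tilde\nu_j-\nu_j$ is at most $C\epsilon_j$. In the coordinate $\zeta$ the displacement is almost a translation:
\begin{equation}\label{E:Tr}
\tilde\alpha_j(\iota_j(\zeta))=\iota_j(\zeta+s_j(\zeta)),\qquad|s_j-1/K|\le2\sup_D|\delta_j'|.
\end{equation}

For large $j$, Corollary~\ref{C:Unif} applies to $(\tau_j\circ\iota_j,\iota_j,n_j)$. It shows that $(\alpha_{j,k}\circ\iota_j)^\#\le1/\eta$ on $B(0,3/2)$ for all $k\le n_j$, and that the set
$$
E_j'=\{\zeta\in\D\colon\iota_j(\zeta)\in E_j,\ \beta_j^\#(\zeta)\ge\eta\}
$$
has $\nu_j$-measure at least $1/2$. We pass to a subsequence along which $\beta_j\to\beta$ on $B(0,3/2)$ and the restrictions of $\nu_j$ to $E_j'$ converge weakly. Let $w$ be a point in the support of their limit, and choose $w_j\in E_j'$ with $w_j\to w$. Then $\beta^\#(w)\ge\eta$. By~\eqref{E:Conv}, the point $w$ lies in the support of $\beta^*\mu_{f_0}$, and so $\beta(w)\in J$.

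Next we apply Lemma~\ref{L:Freeze} on $B(w_j,\rho)$, identified with $\D$ by $\xi\mapsto w_j+\rho\xi$. On this disc $\beta_j$ is injective, and each $\alpha_{j,k}\circ\iota_j$, $k\le n_j$, has an image of diameter at most $1/10$. Since $\iota_j(w_j)\in E_j$, its spherical derivative with respect to $\xi$ at 0 is at least $c\rho R_j\lambda^k$. The parameter varies by at most $2\rho R_j\sup|\tau_j'|$. So the hypotheses hold with a value of $\epsilon$ that tends to 0 as $j\to\infty$. Taking $t=\tau_j(\iota_j(\zeta))$ and using~\eqref{E:Tr}, we obtain
$$
\tilde\beta_j(\zeta)=f_t^{n_j}\big(\iota_j(\zeta+s_j(\zeta))\big)=\beta_j\big(\zeta+1/K+o(1)\big),
$$
uniformly for $\zeta\in B(w,\rho/10)$. Thus $\tilde\beta_j\to\beta(\cdot+1/K)$ on this disc. The measures $\nu_j$ and $\tilde\nu_j$ have the same limit. In terms of $\gamma_K=\beta(w+\cdot)$, formula~\eqref{E:Conv} now gives
\begin{equation}\label{E:Inv}
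\gamma_K(\cdot+1/K)^*\mu_{f_0}=\gamma_K^*\mu_{f_0}\quad\text{on}\ B(0,\rho/10).
\end{equation}

Finally we let $K\to\infty$; note that $\eta$ and $\rho$ do not depend on $K$. The maps $\gamma_K$ are injective on $B(0,\rho)$ and satisfy $\gamma_K^\#\le1/\eta$, $\gamma_K^\#(0)\ge\eta$, and $\gamma_K(0)\in J$. A subsequence converges to an injective map $\gamma$ with $\gamma(0)\in J$. Along this subsequence the maps
$$
\sigma_K(x)=\gamma_K\big(\gamma_K^{-1}(x)+1/K\big)
$$
are eventually defined on a fixed disc about $\gamma(0)$, and they converge to the identity. None of them is the identity, and $\sigma_K^*\mu_{f_0}=\mu_{f_0}$ by~\eqref{E:Inv}. This contradicts~(L).
\qed

\medskip

\begin{theorem}\label{T:Main}
Let $(f,a)$ and $(g,b)$ be dynamical pairs over a connected complex manifold $\Lambda$, and assume that the family $f$ is not exceptional. If $T_{f,a}$ and $T_{g,b}$ are not mutually singular, then the pairs are related. In particular, their degrees are multiplicatively dependent and the two currents are proportional on all of $\Lambda$.
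\end{theorem}
\no
\emph{Proof.}
Both pairs are active. By Lemmas~\ref{L:Crit} and~\ref{L:Struct}, it is enough to show that the set $A$ is not Lebesgue null.

We begin with the case $\dim\Lambda=1$. Let $d$ and $e$ be the degrees, and put $\mu=T_{f,a}$ and $\nu=T_{g,b}$. We work in a coordinate disc in which these measures are not mutually singular. By the differentiation theorems for Radon measures~\cite[Chapter~2]{Ma95}, there is a set of points $t_0$ of positive $\mu$-measure such that $\liminf_{r\to0}r^{-2}\mu(B(t_0,r))>0$ and, for some $\kappa_0>0$ depending on $t_0$,
\begin{equation}\label{E:Leb}
|\nu-\kappa_0\mu|(B(t_0,r))=o\big(\mu(B(t_0,r))\big),\qquad r\to0.
\end{equation}
Let $\KK\subset\MM$ be the countable field generated over $\Q$ by the coefficients of $f$ and $g$. Since $\mu$ has no atoms, we can choose $t_0$ so that, in addition, $f_{t_0}$ is not exceptional and no non-zero element of $\KK$ has a zero or a pole at $t_0$. After an affine change of coordinate, $t_0=0$ and both families are in the local setting of Section~\ref{S:Pairs}. Evaluation at 0 is an isomorphism of $\KK$ onto a subfield $\KK_0$ of $\C$.

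There are $r_j\to0$ with $\mu(B(0,2r_j))\le8\mu(B(0,r_j))$, since otherwise $\mu(B(0,r))=O(r^3)$. Choose $n_j,m_j\ge0$ such that
$$
1\le d^{n_j}\mu(B(0,r_j))<d,\qquad1\le e^{m_j}\mu(B(0,r_j))<e.
$$
On $B(0,2)$ let $\tau_j(z)=r_jz$, $\alpha_j=a_{n_j}\circ\tau_j$, and $\beta_j=b_{m_j}\circ\tau_j$. The measures $T_f[\tau_j,\alpha_j]$ have bounded mass, and they give mass at least 1 to $\D$. By~\eqref{E:Leb}, along a subsequence and for some $\kappa>0$,
\begin{equation}\label{E:TV}
T_g[\tau_j,\beta_j]-\kappa\,T_f[\tau_j,\alpha_j]\to0\quad\text{in total variation}.
\end{equation}
By Lemma~\ref{L:WT} we may assume that $\alpha_j\to\alpha$ and $\beta_j\to\beta$. Then
$$
\beta^*\mu_{g_0}=\kappa\,\alpha^*\mu_{f_0}\ne0.
$$
So $\alpha$ and $\beta$ are non-constant, and both are injective near some point of the support of this measure. We apply~(JX) to $\alpha\circ\beta^{-1}$. It shows that the image of $(\alpha,\beta)$ lies on an irreducible curve that is preperiodic under some $(f_0^k,g_0^l)$. We replace $(k,l)$ by a multiple and add suitable constants to $n_j$ and $m_j$, adjusting $\kappa$ accordingly. The image of $(\alpha,\beta)$ then lies on an invariant irreducible curve $Z$, which is neither horizontal nor vertical.

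We now extend $Z$ to nearby parameters. As in Lemma~\ref{L:Struct}, the normalization of $Z$ carries a self-map $h_0$ of degree $d^k$, and it has genus zero because $f_0$ is not a Latt\`es map. The periodic points of $h_0$ give infinitely many points of $Z$ whose coordinates are algebraic over $\KK_0$. Hence $Z$, a birational parametrization $(X_0,Y_0)\colon\PP\to Z$, and $h_0$ can all be defined over a finite extension $\KK_0(\vartheta_0)$. The minimal polynomial of $\vartheta_0$ is the value at 0 of a monic irreducible polynomial over $\KK$. Since $\vartheta_0$ is a simple root, it extends to a holomorphic germ $\vartheta$ that is a root of the latter polynomial. The field $\KK[\vartheta]$ consists of holomorphic germs at 0, and evaluation maps it isomorphically onto $\KK_0(\vartheta_0)$. Through this isomorphism, $X_0,Y_0,h_0$ extend to families $X,Y,h$ near 0 that satisfy~\eqref{E:Semi}.

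Write $(\alpha,\beta)=(X_0,Y_0)\circ\gamma$ with $\gamma$ holomorphic. Choose a point in the support of $\alpha^*\mu_{f_0}$ whose image under $\gamma$ is not critical for $Y_0$, and let $\Omega$ be a small disc about it. For large $j$, the implicit function theorem gives holomorphic maps $c_j\to\gamma$ on $\Omega$ with $Y_{\tau_j(z)}(c_j(z))=\beta_j(z)$. Put
$$
\tilde\alpha_j(z)=X_{\tau_j(z)}(c_j(z)).
$$
Then $\tilde\alpha_j\to\alpha$, and by Lemma~\ref{L:Semi},
$$
T_f[\tau_j,\tilde\alpha_j]=\frac{\deg X}{\deg Y}\,T_g[\tau_j,\beta_j]\quad\text{on}\ \Omega.
$$
Letting $j\to\infty$ shows that $\kappa\deg X=\deg Y$. Therefore~\eqref{E:TV} is precisely the hypothesis of Theorem~\ref{T:Stab}, and $\tilde\alpha_j=\alpha_j$ for some $j$.

For every $t$ in the open set $\tau_j(\Omega)$, the point $(a_{n_j}(t),b_{m_j}(t))$ thus lies on the curve $(X_t,Y_t)(\PP)$, which is invariant under $(f_t^k,g_t^l)$. The preimage of this curve under $(f_t^{n_j},g_t^{m_j})$ contains the orbit of $(a(t),b(t))$. So $\tau_j(\Omega)\subseteq A$, and the case $\dim\Lambda=1$ is complete.

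The general case follows by slicing. In a chart, a positive $(1,1)$-current is its trace measure times a measurable field of non-zero positive semi-definite Hermitian forms. By Fubini's theorem, for almost every vector $v$ these forms are positive on $v$ almost everywhere. We choose such a $v$ for both currents, and linear coordinates $(s,w)$, $s\in\C$, with $v=\dee/\dee s$. The trace measures are then equivalent to $\int\mu_w\,dw$ and $\int\nu_w\,dw$, where $\mu_w$ and $\nu_w$ are the bifurcation measures of the restrictions of the pairs to the slice with second coordinate $w$. We restrict to a polydisc on which these two integrals are not mutually singular.

Let $E$ be the Borel set of $(s,w)$ at which the ratios
$$
\nu_w(B(s,1/n))/\mu_w(B(s,1/n))
$$
are defined for large $n$ and tend to 0. If $\mu_w$ and $\nu_w$ are mutually singular, then the slice of $E$ carries $\mu_w$ and is $\nu_w$-null. This cannot happen for almost every $w$. On the other hand, the restriction of $f$ to almost every slice is not exceptional. By the one-dimensional case and Lemma~\ref{L:Crit}, the set $A$ contains a non-null collection of whole slices. Hence it is not null.
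\qed

\section{Applications}\label{S:Appl}

\no
Theorem~\ref{T:Main} needs so little from the measures that, for polynomials, its hypothesis can be read off from the sets. The link is a standard comparison with harmonic measure.

\begin{lemma}\label{L:Harm}
Let $B\subset\C$ be a disc and $\Omega\subsetneq B$ a domain. Let $u_1,u_2\ge0$ be continuous subharmonic functions on $B$ that are positive and harmonic on $\Omega$ and vanish on $B\cap\dee\Omega$. Then $\Delta u_1$ and $\Delta u_2$ are not mutually singular.
\end{lemma}
\no
\emph{Proof.}
Fix a closed disc $Q\subset\Omega$. Let $v>0$ be the Perron solution on $\Omega\setminus Q$ with boundary values 1 on $\dee Q$ and 0 on $\dee\Omega$. If $Cu_i\ge1$ on $\dee Q$ for $i=1,2$, then $v\le Cu_i$. So $v$, extended by zero, is continuous on $B\setminus Q$. The functions $v$ and $Cu_i-v$ are non-negative on $B\setminus Q$, vanish on $B\cap\dee\Omega$, and are subharmonic elsewhere. Hence they are subharmonic on $B\setminus Q$, and $0\le\Delta v\le C\Delta u_i$ there. Finally, $\Delta v\ne0$ by the minimum principle.
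\qed

\medskip

\begin{theorem}\label{T:Mand}
Let $(f,a)$ and $(g,b)$ be polynomial pairs over $\Lambda$, where $f$ is not exceptional. Suppose that
$$
M(f,a)\cap U=M(g,b)\cap U
$$
for a domain $U\subseteq\Lambda$ that meets $\dee M(f,a)$. Then the pairs are related. The same conclusion holds if $U\setminus M(f,a)$ and $U\setminus M(g,b)$ merely have one connected component $W\ne U$ in common.
\end{theorem}
\no
\emph{Proof.}
It suffices to prove the second statement. The escape rate $\lim d^{-n}\log^+|a_n|$ is a continuous non-negative potential of $T_{f,a}$. Its zero set is $M(f,a)$, and it is pluriharmonic elsewhere. The same holds for $(g,b)$. Both escape rates are positive on $W$ and vanish on $U\cap\dee W$.

Take a coordinate ball in $U$ centered at a point $t_0\in U\cap\dee W$. Let $t$ be any point of $W$ in this ball such that $f_t$ is not exceptional. The complex line through $t_0$ and $t$ meets the ball in a disc $B$. We apply Lemma~\ref{L:Harm} to the two escape rates and the component of $W\cap B$ that contains $t$. By Theorem~\ref{T:Main} the restrictions of the pairs to $B$ are related, and so $t\in A$. Thus both pairs are active and $A$ has interior points. Lemma~\ref{L:Crit} completes the proof.
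\qed

\medskip

\begin{remark}
The theorem applies when only the boundaries of the two sets agree in $U$, provided that both marked points escape for some parameter in $U$. We do not treat the case of equal boundaries and disjoint escape loci.
\end{remark}

Since $\Lambda$ is arbitrary, one of the pairs may be pulled back by any holomorphic map. This leads to the following three statements about local symmetries. A pair over an algebraic curve is called \emph{algebraic} if the family and the marked point are morphisms.

\begin{corollary}\label{C:Alg}
Let $(f,a)$ and $(g,b)$ be algebraic pairs over smooth irreducible curves $\Lambda_1$ and $\Lambda_2$, where $f$ is not exceptional. Let $\sigma\colon U\to\Lambda_2$ be holomorphic on a domain $U\subseteq\Lambda_1$. Assume either that $T_{f,a}$ and $\sigma^*T_{g,b}$ are not mutually singular on $U$, or that the pairs are polynomial, $U$ meets $\dee M(f,a)$, and $\sigma^{-1}(M(g,b))=M(f,a)\cap U$. Then the graph of $\sigma$ lies on an algebraic curve in $\Lambda_1\times\Lambda_2$.
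\end{corollary}
\no
\emph{Proof.}
By Theorem~\ref{T:Main} or Theorem~\ref{T:Mand}, the pair $(f,a)$ and the pull-back of $(g,b)$ by $\sigma$ are related over $U$. Now pull both pairs back to $\Lambda_1\times\Lambda_2$ by the projections. The corresponding sets $A_{k,l,N}$ are Zariski closed, and by Lemma~\ref{L:Crit} one of them contains the graph of $\sigma$. If it were the whole product, the two pulled-back currents would be proportional by Lemmas~\ref{L:Crit} and~\ref{L:Struct}. This is impossible, since they are non-zero and come from different factors.
\qed

\medskip

A family is \emph{isotrivial} if all its members are conjugate. The next corollary extends the theorem of~\cite{GKN16} mentioned in the Introduction to all non-isotrivial polynomial families, and makes it local.

\begin{corollary}\label{C:Julia}
Let $(f,a)$ be a pair over $\Lambda$ such that $f$ is neither isotrivial nor exceptional. Let $q$ be a rational map of degree at least two, and let $\sigma\colon U\to\PP$ be holomorphic on a domain $U\subseteq\Lambda$. Then $T_{f,a}$ and $\sigma^*\mu_q$ are mutually singular on $U$. If $(f,a)$ and $(q,\sigma)$ are polynomial pairs and $U$ meets $\dee M(f,a)$, then $M(f,a)\cap U$ is not the preimage under $\sigma$ of the filled Julia set of $q$.
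\end{corollary}
\no
\emph{Proof.}
If either statement fails, then $(f,a)$ and $(q,\sigma)$ are related over $U$. So~\eqref{E:Semi} holds with $g_t=q$ for all $t$ outside a proper analytic subset of $U$. For such $t$, the preimage under $X_t$ of a cycle of $f_t$ is finite and forward invariant under $h_t$, and so it contains a periodic point of $h_t$. Comparing leading terms in the iterates of~\eqref{E:Semi} at this point, we see that a positive power of the multiplier of the cycle is a power of a multiplier of $q$.

The multipliers of these maps $f_t$ therefore lie in a fixed countable set. For each period, their symmetric functions are holomorphic in $t$, and hence constant. By McMullen's theorem~\cite{Mc87}, the multipliers determine a non-Latt\`es map up to finitely many conjugacy classes. Thus $f$ is isotrivial over $U$, and then over $\Lambda$, a contradiction.
\qed

\medskip

The bifurcation current $T_f$ of an unmarked family is $dd^c$ of the Lyapunov exponent of $\mu_{f_t}$. Wherever the critical points are given by marked points $c_i$, it equals $\sum_iT_{f,c_i}$; see~\cite{DeM03}. Our last result implies that a local biholomorphism of the moduli space $\Rat_d/\operatorname{PGL}_2(\C)$, other than the identity, carries this current to a mutually singular one.

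\begin{corollary}\label{C:Mod}
Let $f$ and $g$ be families of degree $d\ge2$ over $\Lambda$ whose images in the moduli space are Zariski dense. If $T_f$ and $T_g$ are not mutually singular, then $f_t$ is conjugate to $g_t$ for every $t$.
\end{corollary}
\no
\emph{Proof.}
Outside a proper analytic subset, which neither current charges, the critical points of both families can be marked locally. So over some ball there are marked critical points $c$ of $f$ and $c'$ of $g$ such that $T_{f,c}$ and $T_{g,c'}$ are not mutually singular. The family $f$ is not exceptional, and Theorem~\ref{T:Main} shows that these pairs are related. In Lemma~\ref{L:Struct} we have $k=l$. Hence, for an open set of parameters, $(f_t,g_t)$ has a periodic curve that is neither horizontal nor vertical.

By a theorem of Pakovich~\cite{Pa25} and of Ji and Xie~\cite{JX3}, two maps in a certain non-empty Zariski open subset of the moduli space have such a curve only if they are conjugate. So the maps from $\Lambda$ to the moduli space induced by $f$ and $g$ agree on an open set, and therefore everywhere.
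\qed

\end{document}
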